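\documentclass[reqno,11pt]{amsart}
\usepackage{geometry,amsmath,amssymb}
\usepackage[colorlinks]{hyperref}
\newtheorem{The}{Theorem}[section]
\newtheorem{Cor}[The]{Corollary}
\newtheorem{Lem}[The]{Lemma}
\newtheorem{Pro}[The]{Proposition}
\theoremstyle{remark}
\newtheorem{Rem}{Remark}
\numberwithin{equation}{section}
\newcommand{\T}{\mathbb T}\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}
\newcommand{\cB}{\mathcal B}\newcommand{\cU}{\mathcal U}\newcommand{\cP}{\mathcal P}
\newcommand{\cK}{\mathcal K}\newcommand{\cR}{\mathcal R}
\newcommand{\vep}{\varepsilon}\newcommand{\vph}{\varphi}\newcommand{\tO}{\widetilde O}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\dist}{dist}\DeclareMathOperator{\meas}{meas}
\DeclareMathOperator{\dv}{div}

\title[Generic diffusion along arbitrary curves]{Generic Arnold diffusion along arbitrary curves in \textit{a priori} unstable Hamiltonian systems}
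\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We consider the Hamiltonian
\[h(I)+\sum_{i=1}^n\pm\Big(\frac12p_i^2+V_i(q_i)\Big)+\vep H_1(p,q,I,\vph,t)\]
with any number of rotators and pendulums. Chen and de la Llave showed that, for generic analytic $H_1$, the actions drift by some amount independent of $\vep$. We prove that they can follow, for all time, any prescribed curve of speed at most a constant times $|\vep|/|\log|\vep||$. The admissible $H_1$ form a $C^3$ open and $C^\omega$ dense set. The curve may cross, or remain in, resonances of any multiplicity. No convexity or twist is assumed. We ask only that the resonances of $h$ be thin; this holds for every $h$ after adding almost any linear function, and it cannot be omitted. In the twist case the error is $|\vep|^{1/2}$ up to logarithms, and this exponent is optimal.
\end{abstract}
\maketitle

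\section{Introduction}
This paper concerns how far, along which paths, and how fast the actions of a generic \textit{a priori} unstable system can move. Such a system couples $d$ rotators to $n$ pendulums through a time-periodic perturbation of size $\vep$, and is modelled on Arnold's example \cite{Ar}. The standard conjecture \cite{AKN}, as formulated in \cite[Conjecture 2]{DT}, has three parts: diffusion occurs for an open and dense set of perturbations, it occurs along any curve in the action space, and it can have speed of order $\vep/|\log\vep|$.

Chen and de la Llave \cite{CL} treated all $n$ and $d$, with no convexity or twist condition. Using the mechanism of Gidea, de la Llave and Seara \cite{GLS}, they proved that for an open and dense set of analytic perturbations some orbit drifts by an amount $\rho>0$ independent of $\vep$. The number $\rho$ depends on the perturbation and may be small, and neither the path nor the time is controlled. We prove all three parts of the conjecture for their class of systems, under a weak non-resonance condition on the rotators. We also show that the statement is false without such a condition.

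Let us describe the closest earlier results on large drift. For one pendulum and under the twist condition $\det D^2h\ne0$, the conjecture was proved by Treschev \cite{T04} when $d=1$, and by Treschev \cite{T12} and Davletshin and Treschev \cite{DT} when $d>1$. The theorem of \cite{DT} holds in $C^r$ for $r>d+3$ and in the analytic class, and it permits a more general unperturbed part. It follows within $\vep^{1/(8d)}$ any smooth curve which is transverse to the strong resonances and avoids their intersections. Berti, Biasco and Bolle \cite{BBB} had obtained the speed $\vep/|\log\vep|$ between resonances for trigonometric perturbations, and had proved it optimal. Delshams and Zhang \cite{DZ} proved drift of arbitrary size for generic analytic potentials, with one convex rotator and no time estimate. For other geometric and variational results see \cite{DLS,CY}. Ideas from control theory have been used to obtain qualitative instability in \cite{GLS2,Pa}.

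The new features of our theorem are the following. (I) It covers all $n$ and $d$ without twist, at the optimal order of speed, and needs only three derivatives. (II) It applies to every sufficiently slow curve, with its time parametrization, and the threshold on $\vep$ does not depend on the curve. (III) In the twist case the accuracy is $\vep^{1/2}$ up to logarithms, which is new even for one pendulum.

The proof does not analyse individual resonances. Only one pendulum swings, and in each time interval of length $O(|\log\vep|)$ we let it make zero, one or two turns. We study the set of all positions $(I,\vph)$ that can be reached in this way. A regularized distance to this set satisfies an inequality of Hamilton--Jacobi type. Double turns provide kicks that span $\R^d$ at \emph{every} phase, and this bounds the total variation of the distance function. Thanks to this bound the inequality can be averaged over $\vph$, and resonances enter only through their measure. Single turns then make the reachable set spread in all directions.

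Several ingredients are borrowed. Extending an orbit one excursion at a time by means of the separatrix map is Treschev's approach \cite{T04,T12}. Melnikov functions for several pulses appear in \cite{CKT}. Extrema of the Melnikov potential are used to produce kicks in \cite{BBB,DZ}. Our regularization is an inf-convolution, as in the theory of viscosity solutions \cite{CIL}. Lemma \ref{onto} is essentially \cite[Lemma 4.2]{CL}.

\section{Setup and Main Result}
\subsection{Notation and assumptions}
Let $n,d\ge1$ and $\T=\R/2\pi\Z$. We study
\begin{equation}\label{H}
\mathcal H_\vep=h(I)+\sum_{i=1}^n\pm\Big(\frac12p_i^2+V_i(q_i)\Big)+\vep H_1(p,q,I,\vph,t)
\end{equation}
for $(p,q,I,\vph,t)\in\mathcal D\times\T^n\times\cB\times\T^d\times\T$. The signs are arbitrary. The sets $\mathcal D\subset\R^n$ and $\cB\subset\R^d$ are open balls centred at the origin, and $\mathcal D\times\T^n$ contains the product of the separatrices. We fix any closed ball $\cB_*\subset\cB$ and write $\omega=\nabla h$. Our assumptions are as follows.
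\begin{itemize}
\item[\bf(H1)] $h\in C^3(\overline\cB)$ and $V_i\in C^3(\T)$.
\item[\bf(H2)] Each $V_i$ attains its maximum only at $0$, and $V_i''(0)=-\lambda_i^2$ with $\lambda_i>0$. We normalize $V_i(0)=0$.
\item[\bf(H3)] There are $m\ge0$ and $a,b,C>0$ such that, for all $k\in\Z^d\setminus\{0\}$, all $\sigma>0$ and all balls $B\subset\cB$ of radius $\delta\le1$,
\[\meas\{I\in B:\dist(k\cdot\omega(I),\Z)<\sigma\delta^m\}\le C|k|^b\sigma^a\meas B.\]
\end{itemize}

\begin{Rem}
Condition {\bf(H3)} holds in each of the following cases.

(a) $h\in C^{m+1}(\overline\cB)$, and the vectors $\partial^\alpha\omega(I)$, $1\le|\alpha|\le m$, span $\R^d$ at every point. Indeed, on each small ball some directional derivative of $k\cdot\omega/|k|$, of order between $1$ and $m$, is bounded away from zero, uniformly in $k$. For $\sigma\le1$, van der Corput's sublevel estimate shows that each line in that direction meets the set in {\bf(H3)} in length $O(|k|\sigma^{1/m}\delta)$. The twist condition is the case $m=1$. Every $h$ analytic near $\overline\cB$ for which $\omega(\cB)$ lies in no affine hyperplane is covered, for some $m$.

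(b) $h(I)=\omega\cdot I$ with $(\omega,1)$ Diophantine. Here $m=0$.

(c) $h(I)=h_0(I)+c\cdot I$, for \emph{any} $h_0\in C^3(\overline\cB)$ and almost every $c\in\R^d$. By Fubini's theorem, $\sum_{k\neq0}|k|^{-d-1}\int_\cB\dist(k\cdot\omega,\Z)^{-1/2}dI$ is finite for almost every $c$. Chebyshev's inequality then gives {\bf(H3)} with $m=2d$.
\end{Rem}

We write $C^k$ for the functions of class $C^k$ on the closure of the phase space. For $\kappa>0$, let $C^\omega_\kappa$ be the Banach space of real analytic functions with a bounded holomorphic extension to its complex $\kappa$-neighbourhood. Let $\cP_\kappa\subset C^\omega_\kappa$ be the subspace of potentials, that is, of functions of $(q,\vph,t)$ alone.

\subsection{Main Result}
\begin{The}\label{main}
Assume {\bf(H1)--(H3)}. There are a constant $A_*=A_*(d,a,b)$ and a $C^3$ open set $\cU$ of perturbations with the following properties.
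\begin{enumerate}
\item For every $\kappa>0$ and $H_1\in C^\omega_\kappa$, the set $\{Q\in\cP_\kappa:H_1+Q\in\cU\}$ is open and dense in $\cP_\kappa$. Hence $\cU$ meets each of $C^\omega_\kappa$, $\cP_\kappa$ and $C^k$, $3\le k\le\infty$, in an open and dense set.
\item For every $H_1\in\cU$ there are $v,\vep_0>0$ such that the following holds. If $0<|\vep|<\vep_0$ and $\gamma:\R\to\cB_*$ has Lipschitz constant at most $v|\vep|/|\log|\vep||$, then $\mathcal H_\vep$ has an orbit with
\[|I(t)-\gamma(t)|\le|\vep|^{\frac1{m+1}}\,\big|\log|\vep|\big|^{A_*}\qquad\text{for all }t\in\R.\]
\end{enumerate}
\end{The}

Taking for $\gamma$ a segment, we see that the drift $\rho$ of \cite[Theorem 2.1]{CL} can be any number below the diameter of $\cB_*$.

\begin{Cor}
Let $H_1\in\cU$, and let $U^-,U^+$ be open sets meeting $\cB_*$. For all small $\vep\ne0$ there is an orbit with $I(0)\in U^-$ and $I(T)\in U^+$, where $0<T\le C(H_1)|\log|\vep||/|\vep|$.
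\end{Cor}

The next statement shows what can go wrong, even for constant curves.

\begin{Pro}\label{sharp}
Let $F=k\cdot\omega+k_0$ with $k\in\Z^d\setminus\{0\}$ and $k_0\in\Z$, and let $I_0$ be interior to $\cB_*$. There are $c>0$ and a $C^1$ open set of perturbations, containing an entire function, such that the following holds for small $\vep\neq0$.
\begin{enumerate}
\item If $F$ vanishes near $I_0$, then no orbit satisfies $|I(t)-I_0|\le c$ for all $t$.
\item If $h\in C^{j+1}$ and $F$ has a zero of exact order $j\ge1$ at $I_0$, then there is $I_\vep\in\cB_*$ such that no orbit satisfies $|I(t)-I_\vep|\le c|\vep|^{1/(j+1)}$ for all $t$.
\end{enumerate}
\end{Pro}

\begin{Rem}[\textbf{Optimality}]
By (1), condition {\bf(H3)} cannot be omitted. By (2), the exponent $1/(m+1)$ is optimal for every twist system, with $m=1$. It is also optimal for $h=I^{m+1}$ near $I=0$, for each integer $m\geq1$.

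The order of the speed is optimal too. Take $h=|I|^2/2$, one pendulum $p^2/2+\cos q-1$, and a potential $H_1$ that is a trigonometric polynomial; $\cU$ contains such potentials. By \cite[Theorem 1.2]{BBB}, a drift of fixed size then takes time at least $c|\log\vep|/\vep$.
\end{Rem}

\begin{Rem}[\textbf{What is not proved}]
We do not claim that the dependence on $k$ in {\bf(H3)} is the weakest possible. When {\bf(H3)} fails, the local theorem of \cite{CL} still applies, and we do not decide whether drift of arbitrary size is generic.
\end{Rem}

\subsection{Organization of the paper}
Section \ref{mech} states two hypotheses on the Melnikov potential and derives diffusion from them. Section \ref{proofs} shows that they are generic, and proves the results above. Appendix \ref{app} contains the perturbative analysis of a single step.

\section{Homoclinic excursions and the mechanism of diffusion}\label{mech}
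The substitution $(p,I,\mathcal H_\vep)\mapsto(-p,-I,-\mathcal H_\vep)$ reverses all the signs in \eqref{H} and preserves {\bf(H1)--(H3)}. So we assume from now on that the first pendulum has the sign $+$. In this section and in the appendix $\vep>0$, and
\[\ell=|\log\vep|,\qquad\mu=\sqrt\vep,\qquad\lambda=\lambda_1.\]
We write $X\lesssim Y$, or $X=\tO(Y)$, if $|X|\le\ell^cY$ for all small $\vep$, where the exponent $c$ depends only on $d$ and $b$. The average over $\vph\in\T^d$ is denoted by $\av{\cdot}$.

\subsection{The Melnikov potential for one and two turns}
Put $z_i=(p_i,q_i)$, $z'=(z_2,\dots,z_n)$, $x=(I,\vph)$, $\theta=(\vph,t)$ and $\nu=\nu(I)=(\omega(I),1)$. We order the arguments of $H_1$ as $(z_1,z',I,\theta)$. Let $z^0=(p^0,q^0)$ be the homoclinic orbit of the first pendulum with $p^0>0$ and $q^0(0)=\pi$. Define
\[L(I,\theta)=-\int_\R\big[H_1(z^0(t),0,I,\theta+\nu t)-H_1(0,0,I,\theta+\nu t)\big]\,dt,\]
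and put $\partial_\nu=\nu\cdot\partial_\theta$, $K=\partial_\vph L$ and $M=-\partial_\nu L$. Since $z^0$ tends to the saddle exponentially, $H_1\mapsto L$ is a bounded linear map from $C^3$ to $C^2$.

For given $I$ and $\theta,\theta'\in\T^{d+1}$, consider
\begin{align*}
L_1(\tau)&=L(I,\theta+\nu\tau),\\
L_2(\tau,\tau')&=L(I,\theta+\nu\tau)+L(I,\theta'+\nu\tau')+\lambda^{-1}e^{\lambda(\tau-\tau')}.
\end{align*}
The critical points of $L_2$ are the solutions of
\begin{equation}\label{crit}
M(I,\theta+\nu\tau)=E,\qquad M(I,\theta'+\nu\tau')=-E,\qquad E:=e^{\lambda(\tau-\tau')}.
\end{equation}
Here $\vep E$ will be the energy of the pendulum between its two turns. The \emph{kick} of a critical point is $K(I,\theta+\nu\tau)$ for $L_1$, and $K(I,\theta+\nu\tau)+K(I,\theta'+\nu\tau')$ for $L_2$. Let $\cK_1(I,\theta)$ and $\cK_2(I,\theta,\theta')$ be the sets of kicks of the non-degenerate critical points. We introduce two hypotheses.
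\begin{itemize}
\item[\bf(H4a)] For each $I\in\cB_*$, the origin is interior to the convex hull of $\bigcup_\theta\cK_1(I,\theta)$.
\item[\bf(H4b)] For all $I\in\cB_*$ and $\theta,\theta'\in\T^{d+1}$, the set $\cK_2(I,\theta,\theta')$ spans $\R^d$.
\end{itemize}
At each value of the parameters they involve finitely many non-degenerate critical points. By the implicit function theorem and compactness, they are $C^3$ open conditions on $H_1$.

\subsection{Unstable disks and their successors}
Near $q_i=0$ write $-2V_i=q_i^2\alpha_i$, where $\alpha_i\in C^1$ and $q_i\alpha_i\in C^2$. Then $w_i=q_i\sqrt{\alpha_i}$ is $C^2$, because $w_i'=(\alpha_i+(q_i\alpha_i)')/(2\sqrt{\alpha_i})$. Set $u_i=p_i\pm w_i$ and $s_i=p_i\mp w_i$, according to the sign in \eqref{H}. In these coordinates
\begin{equation}\label{us}
\dot u_i=w_i'(q_i)u_i+\vep R_i^u,\qquad\dot s_i=-w_i'(q_i)s_i+\vep R_i^s,\qquad w_i'(0)=\lambda_i,
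\end{equation}
where $R^u_i,R^s_i$ are $C^1$ functions of all the variables. We use the maximum norm for $u,s\in\R^n$.

A \emph{disk} is a graph $\{s=S(u),\ x=X(u):|u|\le\mu\}$ in which $|S|\le\mu$, and $S$ and $X$ are $\mu$-Lipschitz. Its \emph{base point} is $X(0)$. Let $N$ be the least multiple of $4\pi$ with $N\ge8\ell/\min_i\lambda_i$. A \emph{successor} of a disk is a disk contained in its image under the flow from time $0$ to time $N$. Finally, let
\[f(I,\vph)=(I,\vph+N\omega(I)).\]

\begin{Pro}\label{step}
Assume {\bf(H1), (H2), (H4a), (H4b)}. There are $c_0,v_0>0$ and an open ball $\cB'\supset\cB_*$ with the following property. For small $\vep$ there are maps $Y_*$ and $Y_\xi$ $(\xi\in\R^d,\ |\xi|\le v_0)$ from $\cB'\times\T^d$ to $\R^d$, with
\[\|Y_*\|_{C^1}\lesssim1,\qquad\|Y_\xi\|_{C^1}\lesssim1,\qquad\av{Y_\xi}\equiv\xi.\]
Let $(Y,c)$ be either $(Y_*,c_0)$ or $(Y_\xi,0)$, and let $e\in\R^d$ be a unit vector. Then every disk with base point $x'\in\cB'\times\T^d$ has a successor whose base point $x''$ satisfies
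\begin{equation}\label{move}
\dist(x'',f(x'))\lesssim\vep,\qquad e\cdot(I''-I')\ge\vep\big(e\cdot Y(x')+c\big)-\tO(\vep^{3/2}).
\end{equation}
The estimates are uniform in $\xi$, $e$ and the disk.
\end{Pro}

This is proved in Appendix \ref{app}. Note that $Y_*$ and $Y_\xi$ include the dynamics near the saddles. At a resonance they can have size $\ell$, much larger than any kick. So one cannot simply move in the desired direction at each step.

\subsection{Construction of the diffusing orbits}
\begin{The}\label{diff}
Under {\bf(H1)--(H3), (H4a), (H4b)}, the conclusion of Theorem \ref{main}(2) holds for $\vep>0$.
\end{The}

We choose a large constant $A$, and then a much larger constant $A'\geq 2A$, both depending only on $d,a,b$. The exponents hidden in $\lesssim$ do not depend on $A$ or $A'$. Put
\[\rho=\ell^{-A},\qquad\eta=\rho^{1/(d+2)},\qquad r=\vep/\rho,\qquad\delta=v_0\vep J,\]
where $J$ is the least multiple of $8$ for which $\delta\ge\vep^{1/(m+1)}\ell^{A'}$. For large $A$, the quantities $\tO(\eta)$ and $\tO(\rho)$ below tend to zero with $\vep$. For small $\vep$,
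\begin{equation}\label{scales}
\vep/\delta\le\rho^2,\qquad r/\delta\le\rho,\qquad\delta\le\rho^3,\qquad\mu\le\rho.
\end{equation}
Let $v=v_0\min_i\lambda_i/20$, let $\gamma$ be as in Theorem \ref{main}, and put $\gamma_j=\gamma(jN)$. Then $|\gamma_{j+1}-\gamma_j|\le\delta/(2J)$. Denote by $B_j(R)$ the open ball with centre $\gamma_j$ and radius $R\delta$.

Fix $j_0\in\Z$. A \emph{chain} is a sequence of disks $D_{j_0},\dots,D_j$ such that, for each $i<j$, the base point of $D_i$ lies in $B_i(8)\times\T^d$ and $D_{i+1}$ is a successor of $D_i$. Let $\cR_j$ be the closure of the set of base points of the last disks $D_j$ of all such chains. Thus $\cR_{j_0}=\overline\cB\times\T^d$. Put $\cR_j=\emptyset$ for $j<j_0$. We have to show that $\cR_j\neq\emptyset$ for arbitrarily large $j$.

By Proposition \ref{step} and compactness, if $x'\in\cR_i$ and $I'\in B_i(8)$, then for each $(Y,c)$ and $e$ some $x''\in\cR_{i+1}$ satisfies \eqref{move}.

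Let $\Psi(w)=\vep^2\cosh|w|$ for $w\in\R^d$. This function satisfies
\begin{equation}\label{Psi}
\Psi-\vep^2\le|\nabla\Psi|\le\Psi,\qquad\|D^2\Psi\|\le\Psi.
\end{equation}
Taking for $\vph-\vph'$ a shortest representative, define
\begin{equation}\label{g}
g_j(x)=\min\Big\{1,\ \min_{i\in\Z,\ x'\in\cR_i}\Big[\Psi\Big(\frac{I-I'}r\Big)+\Psi\Big(\frac{\vph-\vph'}\rho\Big)+\frac{|i-j|}J\Big]\Big\}.
\end{equation}
This function is $r^{-1}$-Lipschitz in $I$ and $\rho^{-1}$-Lipschitz in $\vph$, and $|g_{j+1}-g_j|\le1/J$. From now on $\nabla$ and $\dv$ refer to the variable $I$. Put $o_j(I)=\max_\vph g_j-\min_\vph g_j$.

Suppose that $g_j$ is differentiable at $x$ and $g_j(x)<1$. Let $(i,x')$ be a minimizer in \eqref{g}, and let $\Psi_1,\Psi_2$ be the first two terms of the bracket. The bracket touches $g_j$ from above at $x$, so $\nabla g_j(x)=r^{-1}(\nabla\Psi)((I-I')/r)$. Also $g_j(I,\vph')\le g_j(x)-\Psi_2+\vep^2$. Hence
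\begin{equation}\label{terms}
\Psi_1\le r|\nabla g_j(x)|+\vep^2,\qquad\Psi_2\le o_j(I)+\vep^2.
\end{equation}

\begin{Lem}
For each pair $(Y,c)$ of Proposition \ref{step}, almost everywhere in $B_j(7)\times\T^d$,
\begin{equation}\label{HJ}
Y\cdot\nabla g_j+c|\nabla g_j|\le\frac{g_j-g_{j+1}\circ f}\vep+\tO(\rho)\big(|\nabla g_j|+\delta^{-1}\big).
\end{equation}
\end{Lem}
\begin{proof}
Let $x$ be a point of differentiability. If $g_j(x)=1$, then $\nabla g_j(x)=0$ and the inequality is clear. Otherwise take a minimizer $(i,x')$. It satisfies $|I-I'|\le3\ell r$, $|\vph-\vph'|\le3\ell\rho$ and $|i-j|<J$, so $I'\in B_i(8)$. Take $e$ with $\nabla g_j(x)=|\nabla g_j(x)|e$, and take $x''\in\cR_{i+1}$ satisfying \eqref{move}. We use $(i+1,x'')$ as a competitor for $g_{j+1}(f(x))$. The third term of the bracket does not change.

Since $|I''-I'|/r\lesssim\rho$, Taylor's formula and \eqref{Psi} bound the first term by
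\[\Psi_1-(I''-I')\cdot\nabla g_j(x)+\tO(\rho^2)\Psi_1.\]
By \eqref{move}, \eqref{terms} and $|Y(x')-Y(x)|\lesssim\rho$, this is at most
\[\Psi_1-\vep\big(Y(x)\cdot\nabla g_j+c|\nabla g_j|\big)+\tO(\vep\rho)|\nabla g_j|+\vep^2.\]
Finally, $\vph+N\omega(I)-\vph''=\vph-\vph'+\tO(r)$. So the second term is at most $\Psi_2+\tO(r/\rho)$, and $r/\rho\le\vep\rho/\delta$ by \eqref{scales}. Adding the three terms gives \eqref{HJ}.
\end{proof}

Write $\|w\|_{j,R}=\delta^{-d}\int_{B_j(R)}\av{|w|}\,dI$.

\begin{Lem}\label{BV}
For every $j$ we have $\|\nabla g_j\|_{j,6}\lesssim\delta^{-1}$ and $\|o_j\|_{j,6}\lesssim\rho$.
\end{Lem}
\begin{proof}
Take a cutoff $0\le\chi(I)\le1$, supported in $B_j(7)$ and equal to $1$ on $B_j(6)$, with $|\nabla\chi|\le2/\delta$. Integrate \eqref{HJ} for $(Y_*,c_0)$ against $\delta^{-d}\chi$. After an integration by parts, the term containing $Y_*$ is $\tO(\delta^{-1})$. So is the first term on the right, because $\av{g_{j+1}\circ f}=\av{g_{j+1}}$ and $1/(\vep J)=v_0/\delta$. The term $\tO(\rho)|\nabla g_j|$ is absorbed by $c_0|\nabla g_j|$. This proves the first bound.

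By \eqref{HJ}, the positive part of $g_j\circ f-g_j$ is $\lesssim\vep(|\nabla g_j|+\delta^{-1})$. As $g_j\circ f-g_j$ has zero average in $\vph$, it follows that
\[\|g_j\circ f-g_j\|_{j,6}\lesssim\vep/\delta.\]
Let $\hat g_k(I)$, $k\ne0$, be the Fourier coefficients of $g_j(I,\cdot)$, and let $k'=Nk/2\pi\in\Z^d$. Then $|\hat g_k|\le1$ and
\[4\dist(k'\cdot\omega,\Z)\,|\hat g_k|\le\av{|g_j\circ f-g_j|}.\]
Apply {\bf(H3)} to $k'$ and $B_j(6)$, with $\sigma=\ell^{-A'/2}$. We obtain
\[\|\hat g_k\|_{j,6}\lesssim\frac\vep{\sigma\delta^{m+1}}+|k|^b\sigma^a\le\sigma+|k|^b\sigma^a.\]
Since $g_j$ is $\rho^{-1}$-Lipschitz in $\vph$, its Fej\'er mean of order $\lceil\rho^{-2}\rceil$ approximates it uniformly within $C\rho\log(1/\rho)\lesssim\rho$. Therefore $\|o_j\|_{j,6}\lesssim\rho+\rho^{-2(d+b)}(\sigma+\sigma^a)$. We take $A'$ so large that the last term is at most $\rho$.
\end{proof}

Let $\zeta\ge0$ be a standard mollifier on $\R^d$ of radius $\eta\delta$, and put $G_j=\zeta*\av{g_j}$.

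\begin{Lem}\label{spread}
We have $\|G_j-g_j\|_{j,5}\lesssim\eta$. Moreover, for $I\in B_j(5)$ and $|\xi|\le v_0$,
\[G_{j+1}(I)\le G_j(I-\vep\xi)+\tO(\eta/J).\]
\end{Lem}
\begin{proof}
The first claim follows from Lemma \ref{BV}, since $\|G_j-g_j\|_{j,5}\le\eta\delta\|\nabla g_j\|_{j,6}+\|o_j\|_{j,6}$.

For the second, average \eqref{HJ} for $(Y_\xi,0)$ over $\vph$ and integrate against $\chi=\zeta(I-\cdot)$. The left side becomes $-\int\av{g_j\dv(\chi Y_\xi)}$, where $|\dv(\chi Y_\xi)|\lesssim(\eta\delta)^{-d-1}$. By Lemma \ref{BV}, replacing $g_j$ by $\av{g_j}$ here costs $\tO(\rho\eta^{-d-1}/\delta)=\tO(\eta/\delta)$. As $\av{Y_\xi}=\xi$, the resulting expression equals $\xi\cdot\nabla G_j(I)$. By the same lemma, the error term of \eqref{HJ} contributes $\tO(\rho\eta^{-d}/\delta)$. Thus
\[G_{j+1}(I)\le G_j(I)-\vep\xi\cdot\nabla G_j(I)+\tO(\vep\eta/\delta).\]
It remains to apply Taylor's formula. Its remainder is $O(\vep^2/(\eta\delta)^2)$, which is $O(\vep\eta/\delta)$ by \eqref{scales}.
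\end{proof}

\begin{proof}[Proof of Theorem \ref{diff}]
Call an index $j$ \emph{good} if $G_j(I_*)\le1/2$ for some $I_*\in B_j(2)$. The index $j_0$ is good, because $g_{j_0}\le2\vep^2$ on $\cB\times\T^d$. We show that every good index $j$ is followed by a larger one.

\textbf{Step 1: spreading.} Let $j'=j+6J$ and $I\in B_{j'}(1)$. Then $|I-I_*|\le6\delta$, so $I-I_*=6J\vep\xi$ with $|\xi|\le v_0$. The segment from $I_*$ to $I$ lies in $B_i(5)$ for $j\le i\le j'$. Applying Lemma \ref{spread} $6J$ times, we find
\[G_{j'}\le\tfrac12+\tO(\eta)\le\tfrac34\qquad\text{on }B_{j'}(1).\]

\textbf{Step 2: recovering the loss.} Consider the seventeen indices $j_l=j'+lJ/8$, $|l|\le8$. For each of them $B_{j'}(1)\subset B_{j_l}(2)$. By Lemmas \ref{BV} and \ref{spread}, \eqref{scales} and Chebyshev's inequality, there is $x=(I,\vph)\in B_{j'}(1)\times\T^d$ at which $g_{j'}$ is differentiable and
\[|G_{j_l}(I)-g_{j_l}(x)|<\tfrac14\quad(|l|\le8),\qquad r|\nabla g_{j'}(x)|+o_{j'}(I)+2\vep^2\le\tfrac18.\]
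By Step 1, $g_{j'}(x)<1$. A minimizer $(i,x')$ has $|i-j'|<J$, and $\Psi_1+\Psi_2\le1/8$ by \eqref{terms}. Choose $l$ with $|i-j_l|\le J/8$. The same pair $(i,x')$ shows that $g_{j_l}(x)\le1/4$. Hence $G_{j_l}(I)<1/2$, and the index $j_l\ge j+5J$ is good.

\textbf{Step 3: the orbit.} If $j$ is good, then $\cR_i\ne\emptyset$ for some $i>j-J$. So there are chains $D_{j_0},\dots,D_i$ with $i$ arbitrarily large. The orbit through a point of $D_i$ at time $iN$ lies in $D_j$ at each time $jN$, $j_0\le j\le i$. Since $\dot I=O(\vep)$, it satisfies
\[|I(t)-\gamma(t)|\le8\delta+O(\vep\ell)\le9\delta\qquad\text{for }j_0N\le t\le iN.\]
The energies of the pendulums are $O(\vep)$ on disks, hence $O(\vep\ell)$ in between. These orbit segments therefore stay in a fixed compact subset of the phase space. Let $j_0\to-\infty$ and $i\to+\infty$, and take a limit of their positions at time $0$. This gives the required orbit, with $A_*=A'+1$.
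\end{proof}

\section{Proof of main result}\label{proofs}
It remains to prove that {\bf(H4a)} and {\bf(H4b)} are dense conditions.

\begin{The}\label{gen}
Let $H_1\in C^\omega_\kappa$. For $Q$ in a residual subset of $\cP_\kappa$, the perturbation $H_1+Q$ satisfies {\bf(H4a)} and {\bf(H4b)}.
\end{The}

We use two lemmas. Below, $L$ is the Melnikov potential of $H_1+Q$. It is affine in $Q$, and all its $\theta$-derivatives are $C^1$ in $(I,\theta)$.

\begin{Lem}\label{onto}
Fix $I$. By the choice of $Q\in\cP_\kappa$ one can prescribe arbitrarily the $2$-jets of $L(I,\cdot)$ at finitely many distinct points.
\end{Lem}
\begin{proof}
Let $k\in\Z^{d+1}$. The functional
\[\Lambda(w)=\int_\R\big[w(q^0(t))-w(0)\big]e^{ik\cdot\nu t}\,dt\]
is continuous on $C^1(\T)$, and it is non-zero on a narrow non-negative bump at $\pi$. So it is non-zero on some real trigonometric polynomial $w$. For $c\in\mathbb C$, adding $w(q_1)\operatorname{Re}(ce^{ik\cdot\theta})$ to $Q$ adds $-\operatorname{Re}(c\Lambda(w)e^{ik\cdot\theta})$ to $L(I,\cdot)$. Thus any real trigonometric polynomial can be added to $L(I,\cdot)$, and these polynomials realize all jets at finitely many points.
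\end{proof}

\begin{Lem}\label{count}
Let $\mathcal Z$ be a manifold of dimension less than $l$. Let $\mathcal F:\mathcal Z\times\cP_\kappa\to\R^l$ be continuous and $C^1$ in $z\in\mathcal Z$. Suppose that $\mathcal F(z,\cdot)$ is affine and onto for each $z$. Then, for residual $Q$, the map $\mathcal F(\cdot,Q)$ has no zero.
\end{Lem}
\begin{proof}
Let $\Lambda_z$ be the linear part of $\mathcal F(z,\cdot)$. Cover $\mathcal Z$ by countably many compact sets $\mathcal Z'$, near each of which $\Lambda_z$ is invertible on a fixed $l$-dimensional subspace $\mathcal V\subset\cP_\kappa$. The set of $Q$ for which there is a zero in $\mathcal Z'$ is closed. If $Q+Q'$ belongs to it and $Q'\in\mathcal V$, then $Q'=-(\Lambda_z|_{\mathcal V})^{-1}\mathcal F(z,Q)$ for some $z\in\mathcal Z'$. Such $Q'$ form a null subset of $\mathcal V$, because $\dim\mathcal Z<l$. So the closed set has empty interior.
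\end{proof}

\begin{proof}[Proof of Theorem \ref{gen}]
\textbf{Step 1.} For residual $Q$, the following statements hold for all $I\in\cB$ and all $\theta,\theta'$. In each case we apply Lemma \ref{count} to a system with one more equation than unknowns. We restrict the unknowns to the open set where the points at which $L(I,\cdot)$ is evaluated are distinct. Surjectivity then follows from Lemma \ref{onto}, since $L$, $K$, $M$ and $\partial_\nu^2L$ are independent linear functions of a $2$-jet.

(i) \emph{The function $\tau\mapsto M(I,\theta+\nu\tau)$ is not identically zero.} Its vanishing at $2d+2$ fixed points of $[0,1]$ gives $2d+2$ equations in the $2d+1$ unknowns $(I,\theta)$.

(ii) \emph{$L(I,\cdot)$ has at most $d+1$ points of global maximum.} The existence of $d+2$ critical points with a common value gives $(d+2)^2$ equations. The unknowns are $I$, the value and the points, and they number $(d+1)(d+3)$.

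(iii) \emph{For each $I$, at most $d$ vectors of $\mathbb Q^d$ are values of $K(I,\cdot)$ at points where $M=\partial_\nu^2L=0$.} Each of the countably many choices of $d+1$ distinct rational vectors gives $(d+1)(d+2)$ equations in $d+(d+1)^2$ unknowns.

For the last two statements, take $j$ solutions of \eqref{crit} with distinct values of $E$. The $2j$ points $\theta+\nu\tau$ and $\theta'+\nu\tau'$ are then distinct, because $M$ takes distinct values at them.

(iv) \emph{The degenerate critical points of $L_2$ have only finitely many values of $E$.} Let $\beta,\beta'$ be the values of $\partial_\nu^2L$ at the two points. The Hessian of $L_2$ is singular exactly when $(\beta+\lambda E)(\beta'+\lambda E)=\lambda^2E^2$. Equivalently, $\beta=\lambda E(c-1)$ and $\beta'=\lambda E(c^{-1}-1)$ for some $c\ne0$. Together with \eqref{crit}, these are four equations in $(\tau,\tau',c)$. Counting $(I,\theta,\theta')$, we have $4j$ equations in $3j+3d+2$ unknowns. Take $j=3d+3$.

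(v) \emph{For each unit vector $e$, the critical points of $L_2$ with kick orthogonal to $e$ have only finitely many values of $E$.} Counting $e$ among the unknowns, we have $3j$ equations in $2j+4d+1$ unknowns. Take $j=4d+2$.

\textbf{Step 2.} We verify {\bf(H4a)}. By (ii), $L(I,\cdot)$ has a strict local maximum at some $\theta_*$. Fix a small closed ball about $\theta_*$. For all small $\xi\in\R^d$, the function
\[L(I,\theta)-(\xi,-\xi\cdot\omega(I))\cdot(\theta-\theta_*)\]
attains its maximum over this ball at an interior point. At that point $K=\xi$ and $M=0$. By (iii), all but finitely many small rational $\xi$ belong to $\bigcup_\theta\cK_1(I,\theta)$. This gives {\bf(H4a)}.

\textbf{Step 3.} We verify {\bf(H4b)}. Put $M_1(\tau)=M(I,\theta+\nu\tau)$ and $M_2(\tau)=M(I,\theta'+\nu\tau)$. These functions are quasi-periodic and have bounded primitives, so they have mean zero. By (i), each takes both signs. By recurrence, $\liminf M_2<0<\limsup M_2$ at $+\infty$.

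Let $\tau$ tend to an endpoint of a maximal interval on which $M_1>0$. Then $M_1(\tau)\to0$, and $\tau'=\tau-\lambda^{-1}\log M_1(\tau)$ tends continuously to $+\infty$. Hence $M_1(\tau)+M_2(\tau')$ changes sign infinitely often. Its zeros solve \eqref{crit}, with $E\to0$. By (iv), the non-degenerate ones have infinitely many values of $E$. By (v), their kicks span $\R^d$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\cU$ be the set of $H_1\in C^3$ such that both $H_1$ and $-H_1$ satisfy {\bf(H4a)} and {\bf(H4b)}. It is $C^3$ open. Part (1) follows from Theorem \ref{gen} and Baire's theorem, together with the density of entire functions in $C^k$. Part (2) is Theorem \ref{diff}, applied to $H_1$ if $\vep>0$ and to $-H_1$ if $\vep<0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{sharp}]
Put $\psi=k\cdot\vph+k_0t$. If $H_1$ is $C^1$ close to $k\cdot I/|k|^2+\cos\psi$, then along every orbit
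\[|\dot\psi-F(I)-\vep|\le|\vep|/2,\qquad|\dot I-\vep k\sin\psi|\le|\vep|/4.\]
Suppose that $0<\Omega\le|\dot\psi|\le3\Omega$ for all time. Then $\psi$ crosses $[\pi/6,5\pi/6]$ modulo $2\pi$, and this takes time at least $2/(3\Omega)$. During the crossing $I$ changes by at least $|\vep|/(6\Omega)$.

In case (1), for an orbit that stays near $I_0$ we can take $\Omega=|\vep|/2$. The change is then at least $1/3$, which is impossible if $c$ is small.

In case (2), choose a unit vector $e$ such that $F(I_0+se)=F_0s^j+o(s^j)$ with $F_0\ne0$. Let $I_\vep=I_0+|\vep|^{1/(j+1)}e$. If $c$ is small, then for an orbit that stays within $c|\vep|^{1/(j+1)}$ of $I_\vep$ we can take $\Omega=\frac12|F_0||\vep|^{j/(j+1)}$. The change is at least $|\vep|^{1/(j+1)}/(3|F_0|)$, which is again impossible if $c$ is small.
\end{proof}

\appendix
\section{Proof of Proposition \ref{step}}\label{app}
We first solve the equations of each pendulum with all the other variables replaced by a given continuous function $y(t)$. Derivatives with respect to $y$ refer to the supremum norm. We then couple the solutions by a contraction.

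\subsection{Passage near a saddle}
The following boundary value problem is of Shilnikov's type.

\begin{Lem}\label{saddle}
Let $[t^-,t^+]\subset[0,N]$ have length at least $2\ell/\lambda_i$, and let $s^-,u^+=O(\mu)$. Then \eqref{us} has a unique solution of size $O(\mu)$ with $s_i(t^-)=s^-$ and $u_i(t^+)=u^+$. It is $C^1$ in the data, with derivative $O(1)$ in $(s^-,u^+)$ and $O(\vep)$ in $y$. The values $u_i(t^-)$ and $s_i(t^+)$ are $O(\vep)$, and so are their derivatives in $(s^-,u^+,y)$.
\end{Lem}
\begin{proof}
On a ball of radius $O(\mu)$, the right side of \eqref{us} differs from $(\lambda_iu_i,-\lambda_is_i)$ by a $C^1$ term of size $O(\vep)$. Its derivative is $O(\mu)$ in $(u_i,s_i)$ and $O(\vep)$ in $y$. Integrating $s_i$ forward and $u_i$ backward therefore gives a contraction. This yields the solution, the bounds on its derivatives, and
\[s_i(t)=s^-e^{-\lambda_i(t-t^-)}+O(\vep).\]
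For a unit variation of the data, the variation $\tilde s$ of $s_i$ satisfies $\dot{\tilde s}=-(\lambda_i+O(\mu))\tilde s+O(|s_i|+\vep)$. Since $e^{-\lambda_i(t^+-t^-)}\le\vep^2$ and $\mu N\to0$, integration gives $\tilde s(t^+)=O(\vep)$. The argument for $u_i(t^-)$ is symmetric.
\end{proof}

\subsection{Excursions of the first pendulum}
The unperturbed rotation of energy $P>0$ has period $\Pi(P)=\int_0^{2\pi}(2P-2V_1)^{-1/2}dq$. From $V_1=-\lambda^2q^2/2+O(q^3)$ we get, as $P\to0$,
\begin{equation}\label{period}
\Pi(P)=\lambda^{-1}\log(1/P)+O(1),\qquad P\,\Pi'(P)\to-1/\lambda.
\end{equation}
Put $T=\Pi(\vep)$, $t_1=N/2\in2\pi\Z$ and $t_2=t_1+T$. Note that $e^{-\lambda T/2}$ is comparable to $\mu$. For $x'=(I',\vph')$ let $\nu=\nu(I')$ and $\theta_j=(\vph',0)+\nu t_j$. Let
\[y_0(t)=(0,I',\vph'+\omega(I')t)\]
be the unperturbed motion of $y=(z',x)$.

A \emph{move} at $x'$ is one of the following: the empty move, with kick $0$; a non-degenerate critical point of $L_1$ at $(I',\theta_1)$; or a non-degenerate critical point of $L_2$ at $(I',\theta_1,\theta_2)$. All estimates below are uniform when the parameters and the critical point range over a compact set on which non-degeneracy holds.

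\begin{Lem}\label{turn}
Fix $C_1>0$ and a move with kick $\mathbf k$. For $|s^-|,|u^+|\le\mu$ and $\|y-y_0\|\le C_1\mu$, the first pendulum has a solution $z_1$ on $[0,N]$, with $s_1(0)=s^-$ and $u_1(N)=u^+$, such that:
\begin{enumerate}
\item $z_1$ is $C^1$ in $(s^-,u^+,y)$, with derivative $\tO(1)$. The values $u_1(0)$ and $s_1(N)$ and their derivatives are $\tO(\vep)$.
\item The integral $-\int_0^N[\partial_\vph H_1(z_1,y_0,t)-\partial_\vph H_1(0,y_0,t)]\,dt$ equals $\mathbf k+\tO(\mu)$ for moves of the first two kinds, and $\mathbf k+o(1)$ for moves of the third kind.
\end{enumerate}
\end{Lem}
\begin{proof}
For the empty move this is Lemma \ref{saddle}. We treat the other two.

\textbf{Step 1: one turn.} Let $Z(t,P)$ be the unperturbed solution of energy $P$ with $q=\pi$ and $p>0$ at $t=0$. The matrix of the variational equation along $z^0=Z(\cdot,0)$ differs from its value at the saddle by an integrable function. So its propagator from time $t'$ to time $t$ is $O(e^{\lambda|t-t'|})$. The same holds, for times $O(\ell)$, along any curve $O(\mu)$-close to $z^0$. For $P=O(\vep)$ and $|t|\le T/2+O(1)$, Gronwall's inequality and a continuity argument then give
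\[|Z-z^0|\le C\vep e^{\lambda|t|},\qquad|\partial_PZ|\le Ce^{\lambda|t|},\qquad|\partial_P^2Z|\le Ce^{2\lambda|t|}.\]
On the window $|t-t_j|\le T/2$ we write $z_1=Z(t-t_j-\tau,\vep E)$, with $(\tau,E)$ in a bounded set. By the last estimates, this differs from $z^0(t-t_j-\tau)$ by $O(\mu)$, in $C^2$ with respect to $(\tau,E)$. Energy and time are canonical coordinates, so the equations of motion become
\[\dot E=\partial_\tau\Phi,\qquad\dot\tau=-\partial_E\Phi,\qquad\Phi=H_1\big(Z(t-t_j-\tau,\vep E),y(t),t\big).\]
In the same $C^2$ sense, $\Phi=\Phi_0+O(\mu)$ with $\Phi_0=H_1(z^0(t-t_j-\tau),y_0(t),t)$. The function $\Phi_0$ does not depend on $E$, and its first three $\tau$-derivatives are $O(e^{-\lambda|t-t_j|})$. Moreover $\int_\R\partial_\tau\Phi_0\,dt=M(I',\theta_j+\nu\tau)$. By Gronwall's inequality, $\tau$ varies by $\tO(\mu)$ in the window, and the map across the window is
\begin{equation}\label{window}
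(\tau,E)\longmapsto\big(\tau,\ E+M(I',\theta_j+\nu\tau)\big)+\tO(\mu)\quad\text{in }C^1.
\end{equation}
The derivative of the solution with respect to $y$ is $\tO(1)$.

If $E>0$ at the end of the first window, we may pass directly to the second. This only changes $\tau$ into $\tau'=\tau+\Pi(\vep E)-\Pi(\vep)$. By \eqref{period},
\begin{equation}\label{shift}
\tau'=\tau-\lambda^{-1}\log E+o(1)\quad\text{in $C^1$, on compact subsets of }\{E>0\}.
\end{equation}

\textbf{Step 2: matching.} The intervals before the first window and after the last one have length at least $2\ell/\lambda$. We use Lemma \ref{saddle} on each of them.

At the start of the first window, the coordinate $u_1$ of $Z$ is $O(\mu)$ in $C^1$ with respect to $(\tau,E)$. It is positive, because the unperturbed flow near the saddle preserves the sign of $u_1$. The energy is $u_1s_1/2=\vep E$. Let $\bar s$ be the final value of $s_1$ that Lemma \ref{saddle} assigns to the data $(s^-,u_1,y)$. The two pieces join exactly when
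\[E=u_1\bar s/(2\vep).\]
The right side is $O(\mu)$, together with its derivatives in $(\tau,E,s^-,y)$. In the same way, joining at the end of the last window requires the final value of $E$ to equal a function that is $O(\mu)$ in $C^1$.

We now have two equations for the initial values $(\tau,E)$. For one turn, by \eqref{window}, they are $\tO(\mu)$-close in $C^1$ to
\[E=0,\qquad E_1:=E+M(I',\theta_1+\nu\tau)=0.\]
For two turns, by \eqref{window} and \eqref{shift}, they are $o(1)$-close in $C^1$ to
\[E=0,\qquad E_1+M\big(I',\theta_2+\nu(\tau-\lambda^{-1}\log E_1)\big)=0.\]
The latter system is \eqref{crit} with $\tau'$ eliminated. In both cases the move is a non-degenerate zero of the limit system. The implicit function theorem gives a zero at distance $\tO(\mu)$, respectively $o(1)$, with derivative $\tO(1)$ in $(s^-,u^+,y)$. Together with Lemma \ref{saddle}, this proves (1).

Outside the windows $z_1=O(\mu)$. In the $j$-th window $z_1=z^0(t-t_j-\tau_j)+\tO(\mu)$, where $\tau_j$ is the value of $\tau$ at its start. So the integral in (2) equals $\sum_jK(I',\theta_j+\nu\tau_j)+\tO(\mu)$, and (2) follows.
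\end{proof}

\subsection{Construction of a successor}
Fix a disk $(S,X)$ with base point $x'$, a move at $x'$, and $u^+\in\R^n$ with $|u^+|\le\mu$. On the set of pairs $(y,u)$ with $\|y-y_0\|\le C_1\mu$ and $|u|\le\mu$, we define a map $(y,u)\mapsto(\tilde y,\tilde u)$ as follows.
\begin{itemize}
\item Let $z_1$ be given by Lemma \ref{turn}, with data $(S_1(u),u_1^+,y)$.
\item For $i\ge2$, let $\tilde z_i$ be given by Lemma \ref{saddle} on $[0,N]$, with boundary values $(S_i(u),u_i^+)$ and with the other variables taken from $(z_1,y)$.
\item Let $(\tilde I,\tilde\vph)$ start at $X(u)$ and solve
\[\dot{\tilde I}=-\vep\partial_\vph H_1(z_1,y,t),\qquad\dot{\tilde\vph}=\omega(\tilde I)+\vep\partial_IH_1(z_1,y,t).\]
\item Put $\tilde y=(\tilde z_2,\dots,\tilde z_n,\tilde I,\tilde\vph)$. Let $\tilde u$ consist of the unstable coordinates of $z_1,\tilde z_2,\dots,\tilde z_n$ at time $0$.
\end{itemize}
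We have $|\tilde z_i|\le C\mu$ for small $\vep$, with $C$ independent of $C_1$. Also $|\tilde u|\lesssim\vep$. Since $|X(u)-x'|\le\vep$, the pair $(\tilde I,\tilde\vph)$ is within $\tO(\vep)$ of its unperturbed motion. So the map preserves its domain if $C_1$ is large. By the two lemmas it is $\tO(\vep)$-Lipschitz in $y$, and it is $\tO(\mu)$-Lipschitz in $u$ because $S$ and $X$ are $\mu$-Lipschitz.

The fixed point of this contraction is a true orbit. It starts on the disk and has $u(N)=u^+$. It depends on $u^+$ with Lipschitz constant $\tO(1)$. By the two lemmas again, $u(0)$ and $s(N)$ are $\tO(\vep)$ and are $\tO(\vep)$-Lipschitz in $u^+$. The equations for $(I,\vph)$ then show that $x(N)$ is also $\tO(\vep)$-Lipschitz in $u^+$. Hence the endpoints form a disk, which is a successor.

Take $u^+=0$ to find its base point $x''$. We have seen that $\dist(x'',f(x'))\lesssim\vep$. Moreover $|x(0)-x'|\le\mu|u(0)|\lesssim\vep^{3/2}$. Replacing $y$ by $y_0$ in the equation for $I$ costs $\tO(\vep^{3/2})$. So Lemma \ref{turn}(2) gives
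\begin{equation}\label{jump}
\frac{I''-I'}\vep=W(x')+\mathbf k+\mathrm{err},\qquad W(x')=-\int_0^N\partial_\vph H_1(0,y_0(t),t)\,dt.
\end{equation}
The error is $o(1)$ for two turns and $\tO(\mu)$ otherwise. Clearly $\|W\|_{C^1}\lesssim1$ and $\av W=0$.

\subsection{The maps $Y_*$ and $Y_\xi$}
By {\bf(H4b)}, near each $(I,\theta,\theta')$ with $I\in\cB_*$ there are $d$ continuous branches of non-degenerate critical points of $L_2$ with independent kicks. On a smaller neighbourhood, the simplex spanned by $0$ and these kicks contains a fixed ball. Take a finite cover by such neighbourhoods, and combine the centres of the balls by a partition of unity. We obtain $c_0>0$ and a smooth map $\widetilde Y(I,\theta,\theta')$, both independent of $\vep$, such that the convex hull of $0$ and the selected kicks contains the ball of radius $2c_0$ about $\widetilde Y$. Set
\[Y_*(x')=W(x')+\widetilde Y(I',\theta_1,\theta_2).\]
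For each $e$, some selected or empty move has $e\cdot\mathbf k\ge e\cdot\widetilde Y+2c_0$. Thus \eqref{jump} gives \eqref{move}.

Next fix $I_0\in\cB_*$. By {\bf(H4a)} there are non-degenerate critical points of $L_1$, at finitely many phases, whose kicks have $0$ interior to their convex hull. After a shift in $\tau$, these phases have the form $(\vph_l,0)$. The kicks extend to $C^1$ functions $\mathbf k_l(I,\vph)$ near $(I_0,\vph_l)$. Choose narrow bumps $\chi_l(\vph)\ge0$ at the points $\vph_l$, with $\sum_l\chi_l\le1$. Let $\Lambda(I)$ be the matrix with columns $\av{\chi_l\mathbf k_l}$. Then $\Lambda(I_0)$ has rank $d$, and it annihilates a vector $c^0$ with all entries in $(0,1)$. For $I$ near $I_0$ and small $\xi$, the vector
\[c=c^0+\Lambda^{\mathsf T}(\Lambda\Lambda^{\mathsf T})^{-1}(\xi-\Lambda c^0)\]
also has entries in $(0,1)$. So $\sum_lc_l\chi_l\mathbf k_l$ has average $\xi$, and it lies in the convex hull of $0$ and the kicks available at $(I,(\vph,0))$.

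A finite partition of unity in $I$ now gives maps $\widetilde Y_\xi(I,\vph)$ with these two properties, for $I$ near $\cB_*$ and $|\xi|\le v_0$. They are independent of $\vep$ and uniformly bounded in $C^1$. Since $\theta_1=(\vph'+t_1\omega(I'),0)$, we set
\[Y_\xi(x')=W(x')+\widetilde Y_\xi\big(I',\vph'+t_1\omega(I')\big).\]
Then $\av{Y_\xi}=\xi$. For each $e$, some selected or empty move has $e\cdot\mathbf k\ge e\cdot\widetilde Y_\xi$, and \eqref{jump} again gives \eqref{move}.

Both $Y_*$ and $Y_\xi$ have $C^1$ norm $\tO(1)$, because $t_1,t_2=O(\ell)$. Only finitely many compact families of critical points were used, so all the estimates are uniform. This proves Proposition \ref{step}. \qed

\end{document}
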